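\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The depinning law for incommensurate chains]{The depinning law for incommensurate Frenkel-Kontorova chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the speed $v$ of a DC driven, overdamped, strongly pinned Frenkel-Kontorova chain with irrational mean spacing vanishes as the force $F$ decreases to the depinning force $F_c$. For the golden mean, $v$ has the exact order $(F-F_c)^{1/2}|\log (F-F_c)|^{-\kappa}$, where $\kappa=\log\frac{1+\sqrt5}{2}/\log\frac{1+\sqrt3}{2}$. At strong pinning the critical exponent is therefore $1/2$, and not the value near $2/3$ suggested by simulations. For a general irrational spacing we describe $v/(F-F_c)^{1/2}$ by a staircase whose steps are located by a linear recursion in the partial quotients, and we characterize the spacings for which a critical exponent exists. For Diophantine spacings the exponent is $1/2$ on lattices of every dimension. The main tool is the elimination of particles in the reverse of the order in which they are due to jump.
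\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}
\frac{d}{dt}u_j=\eta(\Delta u)_j-W'(u_j)+F,\qquad j\in\Z^d, \label{FK}
\end{equation}
where $(\Delta u)_j=\sum_{i\sim j}(u_i-u_j)$ is the nearest-neighbour Laplacian, $\eta>0$, and the force $F$ is constant. The potential $W$ is $C^3$ and $1$-periodic. We assume that $W'$ attains its maximum only at the integers, and that $W'''(0)<0$. The standard Frenkel-Kontorova chain is the case of $d=1$ and sinusoidal $W$.

We work in the regime of \emph{strong pinning} $0<\eta\le\eta_0$, where $\eta_0>0$ depends only on $W$ and $d$. The coupling $\eta$ stays fixed in all the limits below. The mean spacing $\rho\in\R^d$ is always \emph{non-resonant}, which means that $j\cdot\rho\notin\Z$ for $j\in\Z^d\setminus\{0\}$.

\subsection{The background and motivation}

As (\ref{FK}) preserves order, all the solutions with $\sup_j|u_j(0)-j\cdot\rho|<\infty$ have the same average speed $v=\lim_{t\to\infty}u_j(t)/t$. It is a continuous non-decreasing function of $F$. The \emph{depinning force} $F_c=F_c(\rho)$ is the largest force for which $v=0$. We write
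\[
\eps=F-F_c>0 .
\]

The qualitative dynamics of the chain on either side of $F_c$ is well understood. Following Middleton \cite{Middleton}, uniformly sliding states were constructed by Baesens and MacKay \cite{BM} for rational spacings and by Qin \cite{Qin10,Qin12} for irrational ones; see also \cite{FIM}. Slijep\v{c}evi\'{c} \cite{S14,S15} proved that equilibria and uniformly sliding states make up the whole spatio-temporal attractor, and that an ordered invariant set of Aubry-Mather type exists for every force and spacing. The relation of $F_c$ to invariant circles, and its continuity, are studied in \cite{QW,WMWQ}.

These results do not say how the Aubry-Mather set starts to move, that is, how $v$ depends on $\eps$. This is the basic question in Fisher's view of depinning as a critical phenomenon \cite{Fisher}. A commensurate chain has finitely many degrees of freedom, and a saddle-node bifurcation gives $v\sim\mathrm{const}\cdot\sqrt\eps$. The same law was obtained for lattice fronts by Carpio and Bonilla \cite{CB}, and proved for interfaces in periodic media, under a non-degeneracy condition, by Dirr and Yip \cite{DY}. Scheel and Tikhomirov \cite{ST} found other exponents for a single front in an ergodic medium.

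An incommensurate chain is harder, because at $F=F_c$ infinitely many interacting particles are arbitrarily close to instability. Coppersmith and Fisher \cite{CF} studied numerically the harmonic chain in a strong sinusoidal potential, found non-trivial critical exponents, and conjectured scaling relations between them. For the golden mean their data indicate $v\sim\eps^{\zeta}$ with $\zeta$ close to $2/3$; see also the review \cite{FM}. We know of no analytical determination of $\zeta$ for a pinned incommensurate chain in a smooth potential.

Here we solve this problem at strong pinning. The critical behaviour does differ from the commensurate one, but for typical spacings the difference is a power of $|\log\eps|$.

\subsection{The statement of results}

We write $A\asymp B$ if $A/B$ stays between two positive constants as $\eps\to0$.

\begin{theorem}\label{t1}
Let $d=1$ and $\rho=(\sqrt5-1)/2$. Then
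\begin{equation}
v\asymp\frac{\sqrt\eps}{|\log\eps|^{\kappa}},\qquad
\kappa=\frac{\log\frac{1+\sqrt5}{2}}{\log\frac{1+\sqrt3}{2}}=1.5428\ldots \label{golden}
\end{equation}
The ratio of the two sides has no limit as $\eps\to0$.
\end{theorem}

In particular $\kappa$ does not depend on $W$ or $\eta$. The logarithmic slope of the right-hand side of (\ref{golden}) is $1/2+\kappa/|\log\eps|$. It is about $0.67$ at $\eps=10^{-4}$, and about $0.57$ at $\eps=10^{-10}$. This offers an explanation of the numerical exponent. We do not estimate $\eta_0$, however, and we make no claim about couplings between $\eta_0$ and the Aubry transition.

Theorem \ref{t1} is a case of a law valid for all irrational spacings. By the symmetries $u_j\mapsto u_j+j$ and $j\mapsto-j$ we may assume $1/2<\rho<1$. Let $\rho=[0;1,a_2,a_3,\ldots]$ have the convergents $p_n/q_n$, and put $\delta_n=|q_n\rho-p_n|$. Next to the denominators $q_n$ we introduce a second sequence $\alpha_n$:
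\begin{equation}
\begin{aligned}
q_0=q_1&=1, & q_{n+1}&=a_{n+1}q_n+q_{n-1},\\
\alpha_0=\alpha_1&=1, & \alpha_{n+1}&=\tfrac12(a_{n+1}+1)\alpha_n+\tfrac12\alpha_{n-1}.
\end{aligned}\label{alpha}
\end{equation}
Throughout the paper, $C$ and the constants in $O(\cdot)$ depend only on $W$ and $d$.

\begin{theorem}\label{t2}
Let $d=1$ and let $\rho\in(1/2,1)$ be irrational. There are constants $\Gamma>0$ and $\theta=\log(1/\eta)+O(1)$, and numbers $\eps_n^-<\eps_n^+$ with
\[
\log\eps_n^{\pm}=-(\theta+o(1))\,\alpha_n\qquad(n\to\infty),
\]
such that the following holds.

(i) If $\eps\le\eps_n^-$, then $v\le C\delta_n\sqrt\eps$. If $\eps_{n+1}^+\le\eps\le1$, then $v\ge C^{-1}\delta_n\sqrt\eps$.

(ii) Uniformly for $\eps_{n+1}^+\le\eps\le\eps_n^-$, as $n\to\infty$,
\[
v=(\Gamma+o(1))\,\delta_n\sqrt\eps .
\]
\end{theorem}

Thus the single square-root law of a commensurate chain is replaced by a cascade of such laws, indexed by the convergents of $\rho$. The constant $\Gamma$ is given in (\ref{Gamma}).

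\begin{corollary}\label{c1}
In the setting of Theorem \ref{t2}:

(i) If $\rho$ is a quadratic irrational, then $v\asymp\sqrt\eps\,|\log\eps|^{-\kappa}$, where $\kappa=\lim_n\log q_n/\log\alpha_n$.

(ii) There is an absolute constant $\kappa_0$ such that $v=\sqrt\eps\,|\log\eps|^{-\kappa_0+o(1)}$ for Lebesgue almost every $\rho$.

(iii) For every irrational $\rho$,
\[
\liminf_{\eps\to0}\frac{\log v}{\log\eps}=\frac12,\qquad
\limsup_{\eps\to0}\frac{\log v}{\log\eps}=\frac12+\limsup_{n\to\infty}\frac{\log q_{n+1}}{\theta\alpha_n}.
\]
Hence a critical exponent exists if and only if $\log q_{n+1}=o(\alpha_n)$, and then it equals $1/2$.
\end{corollary}

The exponent $1/2$ is not special to chains. Let $\|x\|$ be the distance from $x$ to $\Z$, and $|j|$ the $\ell^1$ norm of $j$.

\begin{theorem}\label{t3}
Let $d\ge1$. There is $C_1=C_1(W,d,\eta)$ such that, for small $\eps$,
\[
v\le C_1\sqrt\eps\,|\log\eps|^{-d}.
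\]
If in addition $\|j\cdot\rho\|\ge\gamma|j|^{-\nu}$ for some $\gamma,\nu>0$ and all $j\ne0$, then for small $\eps$
\[
v\ge C^{-1}\gamma\sqrt\eps\,(4|\log\eps|)^{-2\nu}.
\]
\end{theorem}

\subsection{The edge of the critical Aubry-Mather set}

All of the above follows from a relation between the speed and a static quantity. At $F=F_c$ there is an ordered family of equilibria $u_j^x=h(x+j\cdot\rho)$, $x\in\R$, constructed in Lemma \ref{l:hull}. The function $h$ is non-decreasing and left-continuous, and it jumps by almost $1$ at each integer. A particle of phase $-s$ lies at the distance
\begin{equation}
y(s)=h(0)-h(-s),\qquad0\le s<1, \label{y}
\end{equation}
from the edge of this gap. The next theorem says that $v$ is of the order of $\sqrt\eps$ times the fraction of particles lying within about $\sqrt\eps$ of the edge.

\begin{theorem}\label{t4}
Let $d\ge1$. There are $K=K(W,d)\ge4$ and $\Gamma=\Gamma(W,\eta,\rho)>0$ such that, for $0<s<1$ and $0<\eps\le1$:

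(i) If $y(s)\le\sqrt\eps/K$, then $v\ge C^{-1}s\sqrt\eps$.

(ii) If $y(s)\ge K\sqrt\eps$, then $v\le Cs\sqrt\eps$.

(iii) If $\eps,s\to0$ in such a way that $y(s-)/\sqrt\eps\to0$ and $y(s)/\sqrt\eps\to\infty$, then $v/(s\sqrt\eps)\to\Gamma$.
\end{theorem}

\subsection{The structure of the paper}

Section \ref{s:example} explains informally where (\ref{alpha}) comes from. In Section \ref{s:hull} we construct $h$ as a minimal solution, as is usual for convex elliptic problems \cite{CR}. Sections \ref{s:elim} and \ref{s:soft} contain the main estimates. There we remove the particles one at a time by Gaussian elimination, in the spirit of the decimation of Dasgupta and Ma \cite{DM}. The pivots are small denominators, but order and convexity bound them from both sides with no arithmetic condition on $\rho$. Theorems \ref{t4} and \ref{t3} are proved in Section \ref{s:speed}, and the results on chains in Section \ref{s:chain}. Two technical proofs are left to the appendices.

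\section{Example: one particle and the golden mean chain}\label{s:example}

This section is heuristic and is not used in the proofs. A single particle near the maximum of $W'$ obeys, after scaling, $\dot p=\eps+p^2$. For $\eps>0$ it needs a time of order $1/\sqrt\eps$ to pass. If instead the force falls short of the threshold by $k$, the particle rests at the distance $\sqrt k$ from the critical point, and its stiffness is also of order $\sqrt k$.

In the golden mean chain the particles jump one at a time, in the order of their phases. A particle of phase $-\delta_n$ is waiting for the jump of a particle at the distance $q_n$. Let $k_n$ be the force which that jump will transmit to it. Until then it falls short of the threshold by about $k_n$, so both $y(\delta_n)$ and its stiffness are about $\sqrt{k_n}$.

A segment of length $q_{n+1}$ consists of segments of lengths $q_n$ and $q_{n-1}$, joined at a particle of stiffness $\sqrt{k_{n-1}}$. Therefore
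\[
k_{n+1}\approx\frac{k_nk_{n-1}}{\sqrt{k_{n-1}}}.
\]
So $|\log k_n|$ grows like $\lambda^n$, where $\lambda^2=\lambda+1/2$, that is $\lambda=(1+\sqrt3)/2$. Recursions of a similar form govern circle maps with a flat interval \cite{GJSTV}.

If $k_{n+1}\ll\eps\ll k_n$, a particle is released at the phase $-\delta_n$ and jumps a time $1/\sqrt\eps$ later. This gives $v\approx\delta_n\sqrt\eps$, and then (\ref{golden}).

\section{The critical Aubry-Mather set}\label{s:hull}

We decrease $\eta_0$ finitely many times without comment. We use freely the comparison principle for sub- and supersolutions of (\ref{FK}) at a bounded distance from each other, also on a subset of $\Z^d$ when they are ordered on its complement.

A \emph{hull function} is a non-decreasing $H:\R\to\R$ with $H(x+1)=H(x)+1$. The increments $H(x+\rho_i)-H(x)$ lie in $[\lfloor\rho_i\rfloor,\lfloor\rho_i\rfloor+1]$ for all $x$. Hence
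\begin{equation}
|\Delta u|\le d\quad\text{whenever}\quad u_j=H(x+j\cdot\rho). \label{lap}
\end{equation}
The next lemma is known for chains \cite{BM,FIM,Qin10,Qin12,S14}. Appendix 1 gives a proof for all $d$.

\begin{lemma}\label{l:slide}
For each $F$ there are a hull function $H$ and a unique $v$ such that $H(x+j\cdot\rho+vt)$ solves (\ref{FK}) for all $x$. If $v\ne0$ then $H$ is $C^1$, and if $v=0$ it can be taken left-continuous. The speed $v=F-\int_0^1W'(H)$ is continuous and non-decreasing in $F$.
\end{lemma}

By (\ref{lap}), the configuration $\lceil j\cdot\rho\rceil$ is a stationary supersolution for $F=W'(0)-d\eta$. Thus $W'(0)-d\eta\le F_c\le W'(0)$. We put
\[
f=F_c-W',\qquad \cN(u)=\eta\Delta u+f(u),
\]
so that (\ref{FK}) becomes $\dot u=\cN(u)+\eps$. Fix $r\in(0,1/10]$ and $\mu>0$, depending only on $W$, such that $\mu\le f''\le2\mu$ on $[-r,r]$. We call the intervals $[m-r,m+r]$, $m\in\Z$, the \emph{wells}. The assumptions on $W$ give
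\begin{equation}
f(p)\ge C^{-1}\|p\|^2-d\eta,\qquad\text{and}\qquad f(p)\ge d\eta+C^{-1}\ \text{ if }\|p\|\ge r. \label{fout}
\end{equation}
Let $f[p,q]=(f(q)-f(p))/(q-p)$ and $f[p,p]=f'(p)$. Within one well $f[p,q]$ increases in both arguments, and for $p\le q$ in that well
\begin{equation}
f'(q)-f[p,q]\ \text{ and }\ f[p,q]-f'(p)\ \text{ lie in }\ \big[\tfrac\mu2(q-p),\,\mu(q-p)\big]. \label{conv}
\end{equation}

\begin{lemma}\label{l:hull}
There is a left-continuous hull function $h$, with $|h(x)-\lceil x\rceil|\le C\sqrt\eta$, such that the configurations $u^x_j=h(x+j\cdot\rho)$ satisfy $\cN(u^x)=0$. The operators $L^x=-\eta\Delta-f'(u^x)$ are positive definite on finitely supported sequences.
\end{lemma}

\begin{proof}
Take $H$ from Lemma \ref{l:slide} at $F=F_c$. By (\ref{lap}) and (\ref{fout}), every hull function of equilibria takes values within $C\sqrt\eta$ of $\Z$. After a translation of $x$, the integer nearest to $H(x)$ is therefore $\lceil x\rceil$.

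For small $\vartheta>0$ the map $u\mapsto u+\vartheta\cN(u)$ preserves order. Iterate it starting from $\underline u^x_j=\lceil x+j\cdot\rho\rceil-r$. As $\cN(\underline u^x)>0$, the iterates increase. They stay below every $z\ge\underline u^x$ with $\cN(z)\le0$, in particular below $H(x+j\cdot\rho)$. Each iterate is given by a left-continuous hull function, and so is their increasing limit $u^x$. It is an equilibrium, so its hull function $h$ obeys the stated bound.

Suppose that the principal Dirichlet eigenvalue of $L^x$ in some box is negative, and let $\chi\ge0$ be the eigenfunction, extended by zero. For small $t>0$, the configuration $z=u^x-t\chi$ satisfies $z\ge\underline u^x$ and $\cN(z)\le0$. This gives $u^x\le z$, which is false. So all these eigenvalues are non-negative. They decrease strictly as the box grows, hence they are positive.
\end{proof}

The function $y$ in (\ref{y}) is thus non-decreasing and right-continuous, with $y(0)=0$ and $y\le C\sqrt\eta$. For a given phase $x$, define the \emph{delay} of the site $j$ by
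\[
\tau_j=\lceil x+j\cdot\rho\rceil-(x+j\cdot\rho)\in[0,1),\qquad\text{and put }y_j=y(\tau_j).
\]
The delays of different sites are different. We write $a\prec c$ if $\tau_a<\tau_c$, so that $a$ jumps before $c$ as $x$ increases. We write $a\prec D$ if $a\prec j$ for all $j\in D$. Note that $u^{x+\tau_c}$ is a translate of $u^0$, with $c$ in the place of the origin.

For $0\le s<1$ consider
\[
L^{x,x+s}=-\eta\Delta-f[u^x,u^{x+s}],\qquad w=u^{x+s}-u^x.
\]
If $\tau_j\ge s$, then $u_j^x$ and $u_j^{x+s}$ lie in the same well. Moreover
\begin{equation}
L^{x,x+s}w=0,\qquad 0\le w\le1,\qquad w_j\ge\tfrac12\ \text{ if }\tau_j<s. \label{w}
\end{equation}
The equation for $w$ gives $\eta\sum_{i\sim j}w_i\le Cw_j$, and so
\begin{equation}
w_i\le(C/\eta)^{|i-j|}w_j . \label{harnack}
\end{equation}
In particular $y(s)>0$ for $s>0$.

\section{The elimination of particles}\label{s:elim}

Fix $x$. We call $M=L^{x,x+s}$, $s\ge0$, \emph{admissible} on $D\subset\Z^d$ if $\tau_j\ge s$ for all $j\in D$. In particular $L^x$ is admissible on every set. On $D$ we have $M\ge L^{x+s}$, so $M$ is positive definite there.

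Let $D$ be finite, and let $G_D$ be the inverse of the restriction of $M$ to $D$, extended by zero. For $a\notin D$, let $\phi^a_D$ be the sequence which solves $M\phi=0$ in $D$ and equals the indicator $1_a$ outside $D$. We define the \emph{stiffness} $\sigma_D(a)$ and the \emph{couplings} $k_D(a,b)=k_D(b,a)$ by
\begin{equation}
M\phi_D^a=\sigma_D(a)1_a-\sum_{b\notin D\cup\{a\}}k_D(a,b)1_b . \label{def}
\end{equation}
Thus $k_\emptyset(a,b)=\eta$ for $a\sim b$, and it is zero otherwise. If $c\notin D$ and $M$ is admissible on $D'=D\cup\{c\}$, then
\begin{equation}
\sigma_D(c)=\min\{\langle M\chi,\chi\rangle:\ \operatorname{supp}\chi\subset D',\ \chi_c=1\}>0, \label{var}
\end{equation}
and one step of Gaussian elimination reads
\begin{equation}
\begin{gathered}
G_{D'}=G_D+\frac{\phi^c_D\otimes\phi^c_D}{\sigma_D(c)},\qquad
\phi^a_{D'}=\phi^a_D+\frac{k_D(a,c)}{\sigma_D(c)}\,\phi^c_D,\\
k_{D'}(a,b)=k_D(a,b)+\frac{k_D(a,c)\,k_D(c,b)}{\sigma_D(c)}.
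\end{gathered}\label{elim}
\end{equation}
So $G_D$, $\phi_D^a$ and $k_D$ are non-negative and increase with $D$. Applying (\ref{elim}) with a given $j\in D$ added last, we also get
\begin{equation}
\phi^a_D(j)\,\phi^b_D(j)\le G_D(j,j)\,k_D(a,b),\qquad j\in D,\ a\ne b. \label{3G}
\end{equation}

The following estimate is the basis of the paper. It expresses the fact that a particle stays in its well under the jumps of all the particles which precede it.

\begin{lemma}\label{l:key}
Let $c\prec D$, and let $M$ be admissible on $D\cup\{c\}$. Then
\begin{equation}
\sigma_D(c)\ge\frac\mu2\,y_c,\qquad\sum_{a\prec c}k_D(a,c)\le2y_c\,\sigma_D(c). \label{key}
\end{equation}
Consequently, for $a\prec c$,
\begin{equation}
\frac{k_D(a,c)}{\sigma_D(c)}\le C\min\Big\{\sqrt\eta,\ \sqrt{k_D(a,c)},\ \sigma_D(c)\Big\}. \label{ratio}
\end{equation}
\end{lemma}

\begin{proof}
Let $w=u^{x+\tau_c}-u^x$, so that $w_c=y_c$. By (\ref{conv}), on $D\cup\{c\}$ we have
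\begin{equation}
M\ \ge\ L^{x,x+\tau_c}\ \ge\ L^{x+\tau_c}+\tfrac\mu2w, \label{chain}
\end{equation}
where the differences are multiplication operators. The first claim follows from (\ref{var}) and Lemma \ref{l:hull}. By (\ref{w}) and (\ref{chain}), $Mw\ge0$ on $D\cup\{c\}$. Pairing (\ref{def}) with $w$, we find
\[
\sigma_D(c)\,y_c\ge\sum_ak_D(a,c)w_a\ge\frac12\sum_{a\prec c}k_D(a,c).
\]
Finally (\ref{key}) gives $k_D(a,c)\le(4/\mu)\sigma_D(c)^2$, and (\ref{ratio}) follows.
\end{proof}

For $c\in D$ put $D_c=\{j\in D:c\prec j\}$.

\begin{lemma}\label{l:decay}
There is $\Phi:\Z^d\to[0,\infty)$, depending only on $W$, $d$ and $\eta$, with $\Phi(0)\ge1$ and $\sum_j\Phi(j)\le1+C\sqrt\eta$, such that the following holds. If $M$ is admissible on $D$ and $a,b\prec D$, $a\ne b$, then
\begin{gather}
k_D(a,b)\le3\eta\,e^{-\sqrt{|a-b|}},\qquad\phi^a_D(j)\le\Phi(j-a). \label{decay}
\end{gather}
The bound on $\phi^a_D$ requires only $a\prec D$. For any $M$ admissible on $D$,
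\begin{gather}
\sum_iG_D(j,i)\le\frac{4}{\inf_{c\in D}\sigma_{D_c}(c)}\le\frac{C}{\inf_{c\in D}y_c}. \label{green}
\end{gather}
\end{lemma}

\begin{proof}
Add the sites of $D$ in the order of decreasing delay. For $a\prec c$ put $\beta(a,c)=k_{D_c}(a,c)/\sigma_{D_c}(c)$. By (\ref{elim}),
\[
k_D(a,b)=k_\emptyset(a,b)+\sum_{c\in D}\frac{k_{D_c}(a,c)\,k_{D_c}(c,b)}{\sigma_{D_c}(c)}.
\]
We argue by induction on the size of $D$. Let $R\ge R'$ be the distances from $c$ to the two sites $a,b$. Apply (\ref{ratio}) to the coupling over the shorter distance. The term with index $c$ is then at most $C\eta^{3/2}\exp(-\sqrt R-\frac12\sqrt{R'})$. Since
\[
\sqrt{|a-b|}\le\sqrt{R+R'}\le\sqrt R+(\sqrt2-1)\sqrt{R'},\qquad\tfrac12-(\sqrt2-1)>\tfrac1{12},
\]
the sum over $c$ is at most $C\eta^{3/2}e^{-\sqrt{|a-b|}}\sum_je^{-\sqrt{|j|}/12}$. As $e<3$, this closes the induction for small $\eta$.

Now (\ref{ratio}) gives $\beta(a,c)\le\bar\beta(c-a)$, where $\bar\beta(j)=C\sqrt\eta\,e^{-\sqrt{|j|}/2}$. By (\ref{elim}),
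\[
\phi^a_D=1_a+\sum_{c\in D}\beta(a,c)\,\phi^c_{D_c},\qquad
G_D=\sum_{c\in D}\frac{\phi^c_{D_c}\otimes\phi^c_{D_c}}{\sigma_{D_c}(c)}.
\]
Iterating the first identity, we obtain the bound on $\phi_D^a$ with the sum of convolution powers $\Phi=\sum_{n\ge0}\bar\beta^{*n}$. The second identity and (\ref{key}) then give (\ref{green}).
\end{proof}

For infinite $D$ and $a,b\prec D$, we define $\phi_D^a$, $k_D(a,b)$, $\sigma_D(a)$ and $G_D$ as monotone limits over finite subsets. We use them only when every site outside $D$ precedes $D$, and we use $G_D$ only when the bound (\ref{green}) is uniform. The identity (\ref{def}) and the estimates above pass to the limit, with an infimum over finitely supported $\chi$ in (\ref{var}). As $\phi^a_D$ and $G_D(j,\cdot)$ are summable, they may be paired with any bounded sequence.

\section{The soft mode and the stiffness}\label{s:soft}

So far we have not used that $F_c$ is the largest force at which the chain is pinned. This is what produces a localized zero mode.

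\begin{proposition}\label{p:soft}
There is $\psi>0$ with $L^0\psi=0$, $\psi_0=1$ and $\sum_{j\ne0}\psi_j\le C\sqrt\eta$. Every solution of $L^0X=0$ which is bounded from above is a multiple of $\psi$.
\end{proposition}

\begin{proof}
Take $x=0$, $M=L^0$, $D=\Z^d\setminus\{0\}$ and $\psi=\phi^0_D$. Then $\psi\le\Phi$, and $L^0\psi=\sigma_*1_0$ with $\sigma_*=\sigma_D(0)\ge0$. If $\psi$ vanished at a site, it would vanish at its neighbours. Hence $\psi>0$.

Suppose $\sigma_*>0$. Since $L^{\tau_c}$ is the translate of $L^0$ by $c$, (\ref{var}) and (\ref{chain}) show that every pivot $\sigma_{D_c}(c)$ is at least $\sigma_*$. By (\ref{green}), $\chi=G_D\mathbf 1$ is bounded, and $L^0\chi=1$ on $D$. After adding a multiple of $\psi$ we have $L^0\chi\ge1$ everywhere. Then $\cN(u^0+t\chi)\le-t/2$ for small $t>0$. So (\ref{FK}) has a stationary supersolution at $F=F_c+t/2$, and $v\le0$ there. This contradicts the definition of $F_c$. Hence $\sigma_*=0$.

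Given $X$, put $\zeta=X-X_0\psi$. Its positive part $\zeta^+$ is bounded and satisfies $L^0\zeta^+\le0$. Pairing with $\psi$ shows that $L^0\zeta^+=0$. A non-negative solution which vanishes at the origin vanishes everywhere. Applying this to $\zeta^+$ and then to $-\zeta$, we get $\zeta=0$.
\end{proof}

We can now reverse the inequalities of Lemma \ref{l:key}.

\begin{proposition}\label{p:stiff}
Let $\tau_c>0$ and $D=\{j:c\prec j\}$. For every $M$ admissible on $D\cup\{c\}$,
\begin{equation}
\frac\mu2\,y_c\le\sigma_D(c)\le8\mu\,y_c,\qquad\sum_{a\prec c}k_D(a,c)\le16\mu\,y_c^2. \label{stiff}
\end{equation}
For the particular operator $\bar M=L^{x,x+\tau_c}$ we also have
\begin{equation}
\sum_{a\prec c}\bar k_D(a,c)\ge\frac\mu2\,y_c^2. \label{kick}
\end{equation}
\end{proposition}

\begin{proof}
By translation assume $c=0$ and $x=-\tau_0$. Write $y=y_0$ and $w=u^0-u^x$. Let $\bar\sigma$, $\bar k_a=\bar k_D(a,0)$, $\phi^a$ and $G$ refer to $\bar M$ and $D$. Since $\bar Mw=0$, pairing (\ref{def}) with $w$ gives $\bar\sigma y=\sum_a\bar k_aw_a\le\sum_a\bar k_a$. Together with (\ref{key}) this is (\ref{kick}).

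Pairing (\ref{def}) with $\psi$ instead, and using $L^0\psi=0$ and (\ref{conv}), we get
\begin{equation}
\bar\sigma-\sum_{a\prec0}\bar k_a\psi_a=\langle\phi^0,(\bar M-L^0)\psi\rangle\le\mu y+\mu\sum_{j\in D}\phi^0_jw_j\psi_j. \label{pair}
\end{equation}
On $D$ we have $w=y\phi^0+\sum_{a\prec0}w_a\phi^a$, as one sees by pairing $\bar Mw=0$ with $G(j,\cdot)$. So by (\ref{3G}), (\ref{green}) and (\ref{key}),
\[
\phi_j^0w_j\le y+G(j,j)\sum_{a\prec0}\bar k_a\le y+\frac Cy\cdot2y\bar\sigma\le C\bar\sigma,\qquad j\in D.
\]
Both sums in (\ref{pair}) are therefore at most $C\sqrt\eta\,\bar\sigma$, and $\bar\sigma\le2\mu y$.

For any admissible $M$ we have, as quadratic forms on $D\cup\{0\}$,
\[
M\le L^x\le L^0+2\mu w\le4\big(L^0+\tfrac\mu2w\big)\le4\bar M.
\]
Now (\ref{stiff}) follows from (\ref{var}) and (\ref{key}).
\end{proof}

\begin{corollary}\label{c:edge}
Let $R(s)=\min\{|j|:j\ne0,\ \|j\cdot\rho\|\le s\}$. For $0<s<1$,
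\[
(\eta/C)^{R(s)}\le y(s)\le e^{-\sqrt{R(s)}/4}.
\]
\end{corollary}

\begin{proof}
Take $x=-s$. Then $a\prec0$ if and only if the fractional part of $a\cdot\rho$ lies in $(0,s]$. The nearest such site is at the distance $R(s)$ from the origin. The lower bound follows from (\ref{w}) and (\ref{harnack}), and the upper bound from (\ref{kick}) and (\ref{decay}).
\end{proof}

\section{The speed of uniformly sliding states}\label{s:speed}

Here we prove Theorems \ref{t4} and \ref{t3}. Let $0<\eps\le1$, so that $v>0$. Let $U_j(t)=H(j\cdot\rho+vt)$ be the solution from Lemma \ref{l:slide}, normalized by $H(0)=r$. Each $U_j$ is non-decreasing in time. We use the variables
\[
T=\sqrt\eps\,t,\qquad X^x(T)=\frac{U(t)-u^x}{\sqrt\eps},\qquad X=X^0,
\]
and for $s\in(0,1)$ we put
\[
S=\frac{s\sqrt\eps}{v},\qquad\omega=\frac{y(s)}{\sqrt\eps}.
\]
Thus the phase $vt$ runs from $-s$ to $0$ as $T$ runs from $-S$ to $0$, and our task is to estimate $S$. With a prime denoting $d/dT$,
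\begin{equation}
(X^x)'=1+Q^x-\eps^{-1/2}L^xX^x, \label{X}
\end{equation}
where $Q^x=\eps^{-1}\big(f(U)-f(u^x)-f'(u^x)(U-u^x)\big)$. Note that $|Q_j^x|\le C(X_j^x)^2$.

\subsection{The lower bound}

We apply Kaplan's test function argument \cite{Kaplan}, with the test function supplied by Section \ref{s:elim}.

\begin{proof}[Proof of Theorem \ref{t4}, (i)]
Take $x=-s$, $M=L^x$, $D=\{j:0\prec j\}$ and $\phi=\phi^0_D$. Let $j\in D\cup\{0\}$ and $m=\lceil x+j\cdot\rho\rceil$. As $s\le\tau_j<1$, we have $r-1\le U_j-m\le r$ for $-S\le T\le0$. Outside the wells $\dot U_j\ge C^{-1}$, by (\ref{lap}) and (\ref{fout}). So on the interval
\begin{equation}
-S+C\sqrt\eps\le T\le0, \label{int}
\end{equation}
$U_j$ is in the same well as $u_j^x$, and $Q^x_j\ge\frac\mu2(X_j^x)^2$.

Let $Z=\langle\phi,X^x\rangle$. For $-S\le T\le0$ we have $|U-u^x|\le3$ at all sites. From (\ref{X}), (\ref{def}) and (\ref{stiff}) we obtain
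\begin{equation}
Z'\ge\sum_j\phi_j(1+Q^x_j)-C\omega|X^x_0|-C\omega^2. \label{Z}
\end{equation}
Recall that $\phi_0=1$ and $\sum_j\phi_j\le2$. If $\omega\le1/K$ and $K$ is large, it follows that on the interval (\ref{int})
\begin{equation}
Z'\ge\frac12+\frac\mu4\sum_j\phi_j(X_j^x)^2\ge\frac12+\frac\mu8Z^2. \label{ric}
\end{equation}
A finite function cannot satisfy this on an interval longer than $4\pi/\sqrt\mu$. Hence $S\le C$.
\end{proof}

\subsection{The upper bound}

We first show that particles far from the edge cannot run ahead of the critical equilibria.

\begin{lemma}\label{l:barrier}
Let $y(s)\ge K\sqrt\eps$ with $K$ large, let $x\in\R$ and $0<\lambda\le1/4$. Suppose that $U_a(t_0)\le u_a^x+\lambda/2$ at all sites with $\tau_a<s$. Then
\[
U(t_0)\le u^x+\lambda(u^{x+s}-u^x)+\sqrt\eps .
\]
\end{lemma}

\begin{proof}
Let $D=\{j:\tau_j\ge s\}$, $M=L^{x,x+s}$, $w=u^{x+s}-u^x$ and $\chi=G_D\mathbf 1$. By (\ref{green}), $0\le\chi\le C/y(s)$. Put $z=u^x+\lambda w+2\eps\chi$.

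On $D$, convexity gives $\cN(u^x+\lambda w)\le0$. Also $f'(u^x+\lambda w)\le f'(u^x)+\frac\mu2w\le f[u^x,u^{x+s}]$ there. So for large $K$,
\[
\cN(z)+\eps\le-2\eps M\chi+C\eps^2\chi^2+\eps\le-\eps+C\eps/K^2\le0\quad\text{on }D.
\]
Outside $D$ we have $U(t)\le z$ for all $t\le t_0$, by (\ref{w}). For sufficiently negative $t$ we have $U(t)\le z$ everywhere. By comparison $U(t_0)\le z$, and $2\eps\chi\le\sqrt\eps$ for large $K$.
\end{proof}

From now on $K\ge4$ is fixed.

\begin{lemma}\label{l:slow}
Let $\omega\ge K$ and $1\le\Lambda\le\omega/2$. There is an interval $J\subset[-S,0]$ on which $X_0$ increases from $-\Lambda$ to $\Lambda$. On $J$ we have $X_j\le C\Lambda$ for all $j$, and the function $Y=\sum_j\psi_j(X_j+\Lambda\psi_j)^+$ satisfies, almost everywhere,
\begin{equation}
X_0'\le Y'\le\sum_{j:\,X_j>-\Lambda\psi_j}\psi_j(1+Q^0_j)\le C\Lambda^2. \label{Y}
\end{equation}
\end{lemma}

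\begin{proof}
Take $x=-s$ and $t_0=-s/v$. At every site $U_a(t_0)\le\lceil x+a\cdot\rho\rceil+r\le u_a^x+1/8$. Lemma \ref{l:barrier} with $\lambda=1/4$ gives $X_0(-S)\le-\frac34\omega+1\le-\omega/2$. Also $X_0(0)=(r-h(0))/\sqrt\eps\ge\omega$. So $J$ exists.

Now take $x=0$, and let $s_0>0$ be the least number with $y(s_0)\ge K\sqrt\eps$. If $T\in J$ and $\tau_a<s_0$, then
\[
U_a-u_a^0=H(vt-\tau_a)-h(-\tau_a)\le H(vt)-h(0)+y(\tau_a)\le(\Lambda+K)\sqrt\eps .
\]
We apply Lemma \ref{l:barrier} with $s_0$ in the place of $s$, and with $\lambda=2(\Lambda+K)\sqrt\eps\le3y(s)\le1/4$. It gives $X_j\le C\Lambda$ on $J$.

As $L^0\psi=0$, the sequence $\zeta=X+\Lambda\psi$ solves $\zeta'=1+Q^0-\eps^{-1/2}L^0\zeta$. The off-diagonal entries of $L^0$ are non-positive, so almost everywhere
\[
(\zeta_j^+)'\le(1+Q_j^0)\,1_{\{\zeta_j>0\}}-\eps^{-1/2}(L^0\zeta^+)_j .
\]
Pairing with $\psi$ removes the last term and gives the middle inequality in (\ref{Y}). The first inequality holds because every $\zeta_j^+$ is non-decreasing. The last one holds because $|X_j|\le C\Lambda$ when $\zeta_j>0$.
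\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}, (ii)]
By Lemma \ref{l:slow} with $\Lambda=1$, $S\ge|J|\ge C^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Dirichlet's theorem gives $R(s)\le Cs^{-1/d}$. Take $s=C_2|\log\eps|^{-d}$, with $C_2$ large depending on $W$, $d$ and $\eta$. By Corollary \ref{c:edge}, $y(s)\ge\eps^{1/4}$, so Theorem \ref{t4}, (ii) applies for small $\eps$.

In the Diophantine case take $s=\gamma(4|\log\eps|)^{-2\nu}$. Then $R(s)\ge(4|\log\eps|)^2$, so $y(s)\le\eps$, and Theorem \ref{t4}, (i) applies for small $\eps$.
\end{proof}

\subsection{The exact constant}

We define
\begin{equation}
\begin{gathered}
\Psi_1=\sum_j\psi_j,\qquad\Psi_2=\sum_j\psi_j^2,\qquad\Psi_3=\frac12\sum_jf''(u_j^0)\psi_j^3,\\
\Gamma=\frac{\sqrt{\Psi_1\Psi_3}}{\pi\Psi_2}.
\end{gathered}\label{Gamma}
\end{equation}
Thus $1/\Gamma$ is the time in which a solution of $\Psi_2\xi'=\Psi_1+\Psi_3\xi^2$ passes from $-\infty$ to $+\infty$.

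\begin{proof}[Proof of Theorem \ref{t4}, (iii)]
Consider a sequence of pairs $(\eps,s)$ as in the statement. By (ii), and by (i) applied just below $s$, we may assume $S\to S_*\in(0,\infty)$. We must show that $S_*=1/\Gamma$. We pass to subsequences freely.

Fix $\Lambda\ge1$ and take $J$ from Lemma \ref{l:slow}. We may assume that its ends converge. The inequality $\dot U_j\ge0$ gives $\eta\sum_{i\sim j}X_i\ge-C|X_j|-\sqrt\eps$. On $J$ we know that $|X_0|\le\Lambda$ and $X_i\le C\Lambda$ for all $i$. By induction on $|j|$, each $X_j$ is therefore bounded on $J$ uniformly in $\eps$. By Helly's theorem these monotone functions converge pointwise.

By (\ref{X}), each $(L^0X)_j$ tends to zero in $L^1(J)$. So by Proposition \ref{p:soft} the limit of $X$ is $\xi(T)\psi$ for almost every $T$. By (\ref{Y}), $\xi$ is Lipschitz and increases from $-\Lambda$ to $\Lambda$. Dominated convergence in (\ref{Y}) gives $\Psi_2\xi'\le\Psi_1+\Psi_3\xi^2$. Hence
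\[
S_*\ge\int_{-\Lambda}^{\Lambda}\frac{\Psi_2\,d\xi}{\Psi_1+\Psi_3\xi^2},
\]
and letting $\Lambda\to\infty$ we get $S_*\ge1/\Gamma$.

For the opposite inequality choose $s'<s$ with $s'/s\to1$. We use (\ref{Z}) and (\ref{ric}) with $x=-s'$, where now $y(s')/\sqrt\eps\to0$. By (\ref{harnack}), $X^x_j-X_j\to0$ for each $j$. Any pointwise limit of the test functions $\phi$ is a bounded solution of $L^0\phi=0$ with $\phi_0=1$, because $u^x\to u^0$ pointwise and $\sigma_D(0)\to0$. Since $\phi\le\Phi$, Proposition \ref{p:soft} shows that $\phi\to\psi$ in $\ell^1$.

The Riccati inequality (\ref{ric}) bounds $Z$ uniformly on compact subintervals of $(-S_*,0)$. It then bounds the integral of $\sum_j\phi_j(X_j^x)^2$ over them. Being monotone, $X_0$ is locally uniformly bounded, so each compact subinterval eventually lies in $J$ for some $\Lambda$. By the first part of the proof and a diagonal argument, $X\to\xi\psi$ almost everywhere on $(-S_*,0)$, with $\xi$ locally Lipschitz.

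The Cauchy-Schwarz inequality controls the tail of the sum defining $Z$, so $Z\to\Psi_2\xi$ in $L^1_{\rm loc}$. Fatou's lemma in (\ref{Z}) now gives $\Psi_2\xi'\ge\Psi_1+\Psi_3\xi^2$ on $(-S_*,0)$. Hence $S_*\le1/\Gamma$.
\end{proof}

\section{The recursion in one dimension}\label{s:chain}

Let $d=1$ and $1/2<\rho<1$. It remains to compute the function $y$.

\subsection{The blocks}

Given $x$, an integer interval $B=[a,b]$, $a<b$, is a \emph{block} if both $a$ and $b$ precede all the sites of its interior $B^\circ$. For $M$ admissible on $B^\circ$ we put $k_B=k_{B^\circ}(a,b)$.

If $B^\circ\ne\emptyset$, the \emph{centre} of $B$ is the interior site $c$ of least delay. It divides $B$ into two blocks $B'=[a,c]$ and $B''=[c,b]$, the \emph{halves} of $B$. The \emph{descendants} of $B$ are $B$ itself, its halves, their halves, and so on. The \emph{depth} is $\ell(B)=0$ if $B^\circ=\emptyset$, and $\ell(B)=1+\max\{\ell(B'),\ell(B'')\}$ otherwise.

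Every site $c$ with $\tau_c>0$ is the centre of exactly one block, whose ends are the nearest sites preceding $c$. In Proposition \ref{p:stiff} the only non-zero couplings are then $k_{B'}$ and $k_{B''}$, and the stiffness equals $\sigma=\sigma_{B^\circ\setminus\{c\}}(c)$. By (\ref{elim}) and (\ref{ratio}),
\begin{equation}
k_B=\frac{k_{B'}k_{B''}}{\sigma}\le C\sqrt\eta\,\min\{k_{B'},k_{B''}\},\qquad\text{so}\qquad k_B\le\eta^{(\ell(B)+1)/3}. \label{split}
\end{equation}

A \emph{principal block} is a block for $x=0$ with one end at the origin. Let $B=[a,b]$ be any block. Replacing $x$ by $x+\min\{\tau_a,\tau_b\}$ lowers all the delays in $B$ by the same amount, and turns $u^x$ into a translate of $u^0$. So the translation which takes the earlier end of $B$ to the origin maps $B$ onto a principal block $P$ and respects descendants. We say that $B$ is a \emph{copy} of $P$. The non-zero end of $P$ has the delay $|\tau_a-\tau_b|$.

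\begin{lemma}\label{l:dist}
Let $B$ be a copy of the principal block $P$. Let $k_B$ refer to any operator admissible on $B^\circ$, and let $k_P$ refer to $L^0$. Then $|\log k_B-\log k_P|\le C\ell(P)$.
\end{lemma}

The proof is in Appendix 2. It is essential that the error is bounded by the depth of the block, which may be far smaller than its length.

For $x=0$, $\tau_j$ is the fractional part of $-j\rho$. The non-zero ends of principal blocks thus correspond to the best one-sided approximations of $\rho$, which are its convergents and intermediate fractions \cite{Khinchin}. Explicitly, the principal blocks are $B_{n,i}$, $n\ge1$, $0\le i\le a_{n+1}$, where the non-zero end of $B_{n,i}$ is
\[
(-1)^n(q_{n-1}+iq_n),\quad\text{with the delay}\quad\delta_{n-1}-i\delta_n .
\]
Let $B_n$, $n\ge0$, be the principal block with the end $(-1)^{n+1}q_n$, of delay $\delta_n$. Then $B_{n,0}=B_{n-1}$ and $B_{n,a_{n+1}}=B_{n+1}$. For $i\ge1$, the halves of $B_{n,i}$ are $B_{n,i-1}$ and a copy of $B_n$.

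We note two consequences. The depths $\ell_n=\ell(B_n)$ satisfy $\ell_0=\ell_1=0$ and $\ell_{n+1}=\ell_n+a_{n+1}$. Also, for $n\ge1$, a principal block whose non-zero end has a delay less than $\delta_{n-1}$ is either $B_n$, or $B_{m,i}$ with $m\ge n$ and $i\ge1$. In both cases it has a copy of $B_n$ among its descendants.

\subsection{The decay of couplings}

Let $A_n=-\log k_{B_n}$, computed for $L^0$. Then $A_0=A_1=\log(1/\eta)$. We put $\delta_{-1}=1$.

\begin{lemma}\label{l:steps}
For $n\ge0$ and $\delta_n\le s<\delta_{n-1}$,
\begin{equation}
\log y(s)^2=-A_n+O(\ell_n+1). \label{ys}
\end{equation}
For $n\ge1$,
\begin{equation}
A_{n+1}=\tfrac12(a_{n+1}+1)A_n+\tfrac12A_{n-1}+O\big(a_{n+1}(\ell_n+1)\big). \label{An}
\end{equation}
\end{lemma}

\begin{proof}
Applying (\ref{stiff}) at the non-zero end of $B_n$, we get $e^{-A_n}\le Cy(\delta_n)^2\le Cy(s)^2$. For $n=0$ the opposite bound is $y\le C\sqrt\eta$. For $n\ge1$, take $x=-s$ and the block with centre $0$. In each of its halves the delays of the two ends differ by at most $s<\delta_{n-1}$. So each half has a copy of $B_n$ among its descendants. By (\ref{kick}), (\ref{split}) and Lemma \ref{l:dist}, $y(s)^2\le Ce^{C\ell_n-A_n}$. This proves (\ref{ys}).

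The centre of $B_{n,i}$ has the delay $s_i=\delta_{n-1}-(i-1)\delta_n$. By (\ref{split}), (\ref{stiff}) and Lemma \ref{l:dist},
\[
-\log k_{B_{n,i}}=-\log k_{B_{n,i-1}}+A_n+\log y(s_i)+O(\ell_n+1).
\]
Here $s_1=\delta_{n-1}$, and $\delta_n<s_i<\delta_{n-1}$ for $2\le i\le a_{n+1}$. So up to $O(\ell_n+1)$, the term $\log y(s_i)$ is $-A_{n-1}/2$ for $i=1$, and $-A_n/2$ for $i\ge2$. Summing over $i$ gives (\ref{An}).
\end{proof}

\begin{lemma}\label{l:theta}
We have $\ell_n/\alpha_n\to0$, and $A_n/\alpha_n$ converges to a limit $\theta=\log(1/\eta)+O(1)$.
\end{lemma}

\begin{proof}
Let $\gamma_n=(\ell_n+1)/A_n$. By (\ref{split}), $\gamma_n\le3/A_0$, which is small. Rewrite (\ref{An}) as
\begin{equation}
A_{n+1}=(1+O(\gamma_n))\big(\tfrac12(a_{n+1}+1)A_n+\tfrac12A_{n-1}\big). \label{rel}
\end{equation}
We may assume that the first factor is at least $0.9$. Then $A_{n+1}\ge0.9A_n$, $A_{n+1}\ge1.26A_{n-1}$ and $A_{n+1}\ge0.45\,a_{n+1}A_n$. For $2\le i\le n$ it follows that
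\[
\frac{a_i}{A_n}\le C(1.1)^{i-n}\frac{a_i}{A_i}\le\frac{C(1.1)^{i-n}}{A_{i-1}}\le\frac{C(1.1)^{-n}}{A_0}.
\]
As $\ell_n=a_2+\dots+a_n$, we get $\gamma_n\le Cn(1.1)^{-n}/A_0$ for $n\ge1$.

Put $\theta_n=A_n/\alpha_n$ and $t_n=\alpha_{n-1}/(2\alpha_{n+1})\le1/3$. By (\ref{alpha}) and (\ref{rel}),
\[
\theta_{n+1}=(1+O(\gamma_n))\big((1-t_n)\theta_n+t_n\theta_{n-1}\big),\qquad\theta_0=\theta_1=A_0.
\]
Hence $\theta_n\le2A_0$ for all $n$, and $|\theta_{n+1}-\theta_n|\le\frac13|\theta_n-\theta_{n-1}|+Cn(1.1)^{-n}$. So $\sum_n|\theta_{n+1}-\theta_n|\le C$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For $n\ge1$ put
\[
\eps_n^-=\big(y(\delta_n)/(Kn)\big)^2,\qquad\eps_n^+=\big(Kn\,y(\delta_{n-1}-)\big)^2.
\]
The sequence $\alpha_n$ grows at least exponentially. So (\ref{ys}) and Lemma \ref{l:theta} give $\log\eps_n^\pm=-(\theta+o(1))\alpha_n$. Claim (i) follows from Theorem \ref{t4}, (ii) with $s=\delta_n$, and from Theorem \ref{t4}, (i) with $s\uparrow\delta_n$. Claim (ii) is Theorem \ref{t4}, (iii) with $s=\delta_n$.
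\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Recall that $1/(2q_{n+1})\le\delta_n\le1/q_{n+1}$. For small $\eps$ choose $n$ with $\theta\alpha_n\le|\log\eps|<\theta\alpha_{n+1}$. Since $\alpha_{m+2}\ge\frac32\alpha_m$ for all $m$, we have $\eps^+_{n+3}\le\eps\le\eps^-_{n-2}$. Therefore
\begin{equation}
\frac1{Cq_{n+3}}\le\frac v{\sqrt\eps}\le\frac C{q_{n-1}}. \label{sand}
\end{equation}

If $a_n$ is eventually periodic, the Perron-Frobenius theorem shows that $q_n$ and $\alpha_n$ are each comparable to a geometric sequence. Then (\ref{sand}) gives (i).

For almost every $\rho$, $n^{-1}\log q_n\to\pi^2/(12\log2)$ by the Khinchin-L\'{e}vy theorem. The recursion for $\alpha_n$ is a product of non-negative matrices over the Gauss map, with integrable logarithm of the norm, applied to the vector $(1,1)$. By the Furstenberg-Kesten theorem \cite{FK}, $n^{-1}\log\alpha_n$ converges almost everywhere to a constant $\lambda_0$, and $\lambda_0\ge\frac12\log\frac32$. Now (\ref{sand}) gives (ii), with $\kappa_0=\pi^2/(12\lambda_0\log2)$.

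By (\ref{sand}), the lower limit in (iii) is at least $1/2$. At $\eps=\eps_n^+$ we have $v\ge\sqrt\eps/(Cq_n)$, and $\log q_n\le\ell_n=o(\alpha_n)$. So it equals $1/2$. At $\eps=\eps_n^-$ we have $v\le C\sqrt\eps/q_{n+1}$, which bounds the upper limit from below as required. Finally, every small $\eps$ satisfies $\eps_{n+1}^+\le\eps<\eps_n^+$ for some large $n$, and then
\[
\frac{\log v}{\log\eps}\le\frac12+\frac{\log(Cq_{n+1})}{|\log\eps_n^+|}.
\]
This completes the proof of (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Here $a_n=1$ for all $n$. So $q_n$ and $\alpha_n$ are asymptotic to positive multiples of $\big(\frac{1+\sqrt5}2\big)^n$ and $\big(\frac{1+\sqrt3}2\big)^n$, and (\ref{golden}) is Corollary \ref{c1}, (i).

For large $n$ we have $\eps_{n+1}^+<\eps_n^-$. By Theorem \ref{t2}, (ii), the ratio of the values of $v/\sqrt\eps$ at these two points tends to $1$. The ratio of the values of $|\log\eps|^\kappa$ tends to $\frac{1+\sqrt5}2$. Hence $v|\log\eps|^\kappa/\sqrt\eps$ has no limit.
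\end{proof}

\section{Appendix 1: on the existence of hull functions}

\begin{proof}[Proof of Lemma \ref{l:slide}]
Let $\Delta_\rho H(x)=\sum_{i=1}^d\big(H(x+\rho_i)-2H(x)+H(x-\rho_i)\big)$. Consider the equation
\[
\partial_tH=\eta\Delta_\rho H-W'(H)+F
\]
for functions with $H(x+1)=H(x)+1$. Its right-hand side is globally Lipschitz in $L^1(0,1)$. Its semiflow preserves order and commutes with translations of $x$, so it maps hull functions to hull functions.

Since $\int_0^1H(x+z)\,dx=\int_0^1H(x)\,dx+z$, each hull function has a unique translate with $\int_0^1H=0$. These translates form a compact convex subset of $L^1(0,1)$, on which we obtain a continuous semiflow. By Schauder's theorem, the fixed points of its time-$2^{-n}$ maps form a decreasing sequence of non-empty compact sets. A point $H$ of their intersection evolves as $H(\cdot+z(t))$, where $z$ is continuous and additive. Thus $z(t)=vt$, and
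\[
vH'=\eta\Delta_\rho H-W'(H)+F
\]
in the sense of distributions.

If $v\ne0$, then $H$ is Lipschitz, and hence $C^1$. If $v=0$, its left-continuous version satisfies the equation everywhere. Integration gives the formula for $v$. Uniqueness and monotonicity of $v$ follow from the comparison principle. Continuity follows from uniqueness and the compactness of the set of normalized hull functions.
\end{proof}

\section{Appendix 2: on the distortion of couplings}

For a block $B=[a,b]$ and an operator admissible on $B^\circ$, write $G_B$, $\phi_B^a$, $\phi_B^b$ for the objects associated with $D=B^\circ$. Put
\[
N_B^a=\sum_{j\in B^\circ}G_B(j,j)\,\phi^a_B(j),
\]
and define $N_B^b$ in the same way.

\begin{lemma}\label{l:N}
There is $C_3=C_3(W)$ such that $N_B^a,N_B^b\le C_3\,\ell(B)$.
\end{lemma}

\begin{proof}
We use induction on the depth, the case $\ell(B)=0$ being trivial. Let $c$ be the centre, and let $B'=[a,c]$ and $B''=[c,b]$ be the halves. Let $\sigma$ and $\phi=\phi^c$ correspond to $D=B^\circ\setminus\{c\}$, and put $\beta=k_{B'}/\sigma$. By (\ref{elim}), for $j\in B^\circ$,
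\[
G_B(j,j)=G_{B'}(j,j)+G_{B''}(j,j)+\phi_j^2/\sigma,\qquad\phi_B^a(j)=\phi^a_{B'}(j)+\beta\phi_j .
\]
Multiplying and summing, we get
\[
N_B^a=N_{B'}^a+\beta(N_{B'}^c+N_{B''}^c)+\frac1\sigma\sum_j\phi_j^2\,\phi^a_{B'}(j)+\frac\beta\sigma\sum_j\phi_j^3 .
\]
By (\ref{3G}), the third term is at most $\beta N_{B'}^c$. By (\ref{ratio}) and (\ref{decay}), the last term is at most a constant, which we call $C_3/2$.

Let $\ell'=\ell(B')$ and $m=\ell(B)-1\ge\ell'$. The induction hypothesis gives
\[
N_B^a\le C_3\big(\ell'+3\beta m+\tfrac12\big).
\]
Now $\ell'\le c-a$, and $\beta\le C\sqrt\eta\,e^{-\sqrt{c-a}/2}$ by (\ref{ratio}) and (\ref{decay}). So for small $\eta$ we have $3\beta\ell'\le1/2$ and $3\beta\le1$. Hence $3\beta m\le\frac12+m-\ell'$, and $N_B^a\le C_3(m+1)$. The argument for $N^b_B$ is the same.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:dist}]
The restriction of an admissible operator $M$ to $B^\circ$ is tridiagonal, so Cramer's rule gives $k_B=\eta^{b-a}/\det M|_{B^\circ}$. We compare $L^x$ with two operators.

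The first is the given operator $M=L^{x,x+s}$, for which we put $w=u^{x+s}-u^x$. The second is $M=L^{x'}$ with $x'=x+\min\{\tau_a,\tau_b\}$, for which we put $w=u^{x'}-u^x$. In the second case $B$ is a block for $x'$ of the same depth, and its coupling is exactly $k_P$.

In both cases Lemma \ref{l:N} applies to $M$. On $B^\circ$ we have $Mw\le0$, and $L^x-M$ is the multiplication by a sequence between $0$ and $2\mu w$. As $G_B\ge0$ and $w\le1$, it follows that $w\le\phi^a_B+\phi^b_B$ on $B^\circ$. By the concavity of $\log\det$,
\[
0\le\log\frac{\det L^x|_{B^\circ}}{\det M|_{B^\circ}}\le2\mu\sum_{j\in B^\circ}G_B(j,j)\,w_j\le2\mu(N_B^a+N_B^b)\le C\ell(B).
\]
The two cases together prove the lemma.
\end{proof}

\end{document}
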